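\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\title{Partial Hochschild homology of Soergel bimodules\\ and knots colored by arbitrary Young diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}

\def\done{\hfill\rule{6pt}{6pt}}
\def\C{\mathbb{C}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MF}{MF}

\begin{document}
\maketitle
\begin{abstract}
In this paper we assign to every knot and every Young diagram $\lambda$ a finite-dimensional triply graded homology, whose Euler characteristic is the reduced $\lambda$-colored HOMFLY-PT polynomial. For every division of the rows, or of the columns, of $\lambda$ into two diagrams, we construct a differential whose homology is the tensor product of the two smaller invariants. Consequently, the dimension is at least the $|\lambda|$-th power of the uncolored one. We also construct the $sl(N)$ differentials, and prove that the theory is the large $N$ limit of reduced colored $sl(N)$ homologies.
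\end{abstract}

\section{Introduction}

Soergel bimodules \cite{So} are the direct summands of tensor products of polynomial rings over rings of partially symmetric polynomials. They categorify the Hecke algebra, and Rouquier \cite{Ro} attached a complex of them to every braid. Khovanov \cite{Kh} showed that the Hochschild homology of this complex gives the triply graded link homology of \cite{KR2}.

A version for links colored by exterior powers was proposed by Mackaay, Sto\v si\'c and Vaz \cite{MSV}, and established by Webster and Williamson \cite{WW}. Sto\v si\'c's computation \cite{St} of the bimodule maps into $R_{k,l}\otimes_{k+l}R_{k,l}$, and of its Hochschild homology, was a step in that program.

The colored HOMFLY-PT polynomial, however, is defined for every Young diagram $\lambda$. Gukov and Sto\v si\'c \cite{GS}, and then Gorsky, Gukov and Sto\v si\'c \cite{GGS}, predicted that its reduced version is the Euler characteristic of a \emph{finite-dimensional} homology. This homology should specialize to $sl(N)$ homologies, carry differentials that remove rows or columns of the color, and grow exponentially with the color.

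Wedrich \cite{We} constructed such a theory for diagrams with one column, and posed the case of other colors as an open problem. Homologies for other colors have been defined using categorified projectors \cite{Ca,Ho,EH}, or using the symmetric group action on cables \cite{GW}. These triply graded theories are unreduced, and infinite-dimensional already for the unknot. For torus knots colored by one row or one column there are explicit computations, and exponential growth is known \cite{HM,Co}.\\

In this paper we construct a finite-dimensional homology $\cH_\lambda(K)$ for all knots $K$ and all diagrams $\lambda$. We cut $K$ open and take its cable with $n=|\lambda|$ strands. Partial Hochschild homology turns this tangle into a finite complex of Soergel bimodules. We prove that, modulo lower cells, this complex multiplies every indecomposable bimodule in the Kazhdan-Lusztig cell of $\lambda$ by the same graded vector space. That space is $\cH_\lambda(K)$. No projectors are needed.

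Next, we show that any set of rows,  or any set of columns, can be split off from the color by a differential. This gives
$$\dim\cH_\lambda(K)\ \ge\ \big(\dim\cH_{(1)}(K)\big)^{|\lambda|},$$
together with two graded refinements. Finally, we construct the differentials $d_N$. The mirror symmetry and the fourth grading conjectured in \cite{GS,GGS} are not proved here, and we do not determine for which knots the inequality is an equality.

Several ideas come from earlier work. On the level of polynomials, the eigenvalue description is Morton's \cite{Mo}. The action of a central complex on cells was studied for the full twist by Elias and Hogancamp \cite{EH}. The derived partial trace is Hogancamp's \cite{Ho}. HOMFLY homology of oriented tangles is the subject of a recent paper of Ballinger and Conners \cite{BC}; we give a proof of the tangle invariance that we need, without claiming it as new. The splitting of rows is modeled on the deformations of Rose and Wedrich \cite{RW,We}, and the splitting of columns on those of Batson and Seed \cite{BS} and Gorsky and Hogancamp \cite{GH}.

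Section \ref{s2} collects the facts about cells. Section \ref{s3} treats partial Hochschild homology. The colored homology is defined in section \ref{s4}, the splitting differentials are constructed in section \ref{s5}, and the $sl(N)$ differentials in section \ref{s6}.

\section{Soergel bimodules and cells}\label{s2}

Let $R=\C[z_1,\ldots,z_n]$ with $\deg z_i=2$. On a bimodule, the left action is written with the variables $z_i$ and the right action with $z'_i$. The upward shift of degree is denoted by $q$. For a composition $\mathbf k=(k_1,\ldots,k_r)$ of $n$, let $R_{\mathbf k}$ be the ring of invariants of $S_{\mathbf k}=S_{k_1}\times\cdots\times S_{k_r}$, and put
$$B_{\mathbf k}=q^{-\sum\binom{k_i}{2}}R\otimes_{R_{\mathbf k}}R.$$
If $S_{\mathbf k}$ is generated by the transposition $s_i$, we write $B_i$.\\

\textbf{Notational convention: Juxtaposition means tensor product over $R$, and $\boxtimes$ means tensor product over $\C$. A bimodule is extended to more strands by adding trivial strands on the right. ``Summand'' always means direct summand up to a shift.}\\

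The indecomposable Soergel bimodules are, up to shift, the bimodules $B_w$ with $w\in S_n$. Their classes form the Kazhdan-Lusztig basis of the Hecke algebra. Apart from the scalar endomorphisms, all homogeneous maps between the $B_w$ have positive degree.

Let $\sh(w)$ be the Robinson-Schensted shape of $w$, normalized by $\sh(1)=(n)$. The bimodule $B_{\mathbf k}$ equals $B_w$ for the longest element $w$ of $S_{\mathbf k}$, and the columns of $\sh(w)$ have lengths $k_i$. In particular, if $\lambda'$ is the conjugate partition, then $B_{\lambda'}$ has shape $\lambda$. We order partitions by dominance. The following facts on cells can be found in \cite{KL,Ge}; here $Y,Y'$ denote Soergel bimodules.
\begin{itemize}
\item[(C1)] If $B_v$ is a summand of $YB_wY'$, then $\sh(v)\le\sh(w)$. If $\sh(v)=\sh(w)$, then $B_v$ is a summand of some $YB_wY'$.
\item[(C2)] If $\sh(v)=\sh(w)$ and $B_v$ is a summand of both $YB_w$ and $B_wY'$, then $v=w$.
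\item[(C3)] The subquotient of the Hecke algebra spanned by the $B_w$ of shape $\lambda$ is a sum of copies of the irreducible representation labeled by $\lambda$.
\end{itemize}
Thus the color $(1^n)$ corresponds to $B_{(n)}$, that is, to the exterior power.

We need the multiplicity of $B_w$ as a functor on all bimodules. The non-invertible homogeneous maps from $B_w$ to the various $B_v$ span a finitely generated $R$-module. Collect its generators into one map $g:B_w\to B'$, and put
\begin{equation}\label{tau}
\tau_w(M)=\Hom(B_w,M)\,/\,\Hom(B',M)\circ g.
\end{equation}
Then $\tau_w(\bigoplus_v V_v\otimes B_v)=V_w$ for graded vector spaces $V_v$. For every $M$, the variables $z_i$ and $z'_i$ act by zero on $\tau_w(M)$. If $M$ is a finitely generated module over a larger polynomial ring $S\supset\C[z,z']$, then so is $\tau_w(M)$, and $\tau_w$ commutes with flat extensions of $S$.

The simplest case of the bimodule map of \cite{St} is $\Delta:R\to B_i$, $\Delta(1)=z_i-z'_{i+1}$. If $\mathsf m:B_i\to R$ is the multiplication, then
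\begin{equation}\label{dots}
\mathsf m\Delta=z_i-z'_{i+1}\ \mbox{ on }R,\qquad \Delta\mathsf m=z_i-z'_{i+1}\ \mbox{ on }B_i.
\end{equation}
Denote the cohomological shift by $t$. The Rouquier complexes of the generators of the braid group are
$$T_i=\big(B_i\xrightarrow{\ \mathsf m\ }tq^{-1}R\big),\qquad T_i^{-1}=\big(t^{-1}qR\xrightarrow{\ \Delta\ }B_i\big).$$
Their product $T(\beta)$ along a braid word depends, up to homotopy equivalence, only on the braid $\beta$ \cite{Ro}. Up to a shift, it is quasi-isomorphic to $R$ twisted by the permutation of $\beta$. By (\ref{dots}), the variables at the two ends of a strand act on $T(\beta)$ by homotopic maps.

\section{Partial Hochschild homology of a braid as an invariant of a tangle}\label{s3}

We work in the derived category of graded bimodules, and denote its homological shift by $a$. Let $\cD_n$ be the full subcategory of objects isomorphic to $\bigoplus_w V_w\otimes B_w$. Here $V_w$ is an $(a,q)$-graded vector space with finite-dimensional pieces, bounded in $a$ and bounded below in $q$. We regard $\cD_n$ as an additive category and form its bounded homotopy category $K^b(\cD_n)$, whose shift is $t$.

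For $X\in\cD_n$, let $h(X)$ be its homology bimodule and put $\tau_w(X)=\tau_w(hX)$. Both functors are applied to complexes term by term.

A morphism in $\cD_n$ that is inverted by all $\tau_w$ is an isomorphism. Indeed, on homology its remaining components lower the $q$-degree in the spaces $V_w$, and so are locally nilpotent. It follows that an idempotent is conjugate to one that acts on the $V_w$ alone, so $\cD_n$ is closed under summands. By Gaussian elimination, every $X\in K^b(\cD_n)$ is equivalent to a \emph{minimal} complex, whose differential is killed by all $\tau_w$. The multiplicity of $B_w$ in the minimal complex is the homology $H(\tau_wX)$.

We shall often use the perturbation lemma. Let $(C,d)$ be retracted onto a complex with zero differential, with inclusion $i$, projection $p$ and homotopy $s$. If $d+e$ is a differential and $se$ is nilpotent, then $(C,d+e)$ is equivalent to the retract with the differential
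\begin{equation}\label{hpl}
\sum_{j\ge0}\pm\, p\,e\,(se)^j\,i.
\end{equation}

For $X$ on $n+1$ strands, let $\Pi X$ be the Koszul complex
$$aq^2X\xrightarrow{\ z_{n+1}-z'_{n+1}\ }X,$$
regarded as an object on $n$ strands. Then $h\Pi^kX$ is the Hochschild homology of $X$ with respect to the last $k$ variables. There are the usual natural isomorphisms
\begin{equation}\label{trace}
\begin{array}{c}
\Pi^k(YXY')\cong Y(\Pi^kX)Y',\qquad \Pi^k(Y\boxtimes X)\cong Y\boxtimes\Pi^kX,\\[3pt]
\Pi^k\big((R\boxtimes Z)X\big)\cong\Pi^k\big(X(R\boxtimes Z)\big),
\end{array}
\end{equation}
where $Y,Y'$ involve only open strands and $Z$ involves only the $k$ closed ones.

\begin{lemma}\label{markov}
The functor $\Pi$ maps $\cD_{n+1}$ to $\cD_n$. Moreover, $\Pi T_n\simeq aqt\,R$ and $\Pi T_n^{-1}\simeq q^{-1}R$.
\end{lemma}

\textbf{Proof:}

Every element of $S_{n+1}$ has a reduced word that contains $s_n$ at most once. By (\ref{trace}), it therefore suffices to treat the identity bimodule and $B_1$, with $n=1$. Put $R=\C[z_1]$. The identity bimodule gives $(1+aq^2)R[z_2]$. On $B_1$, the map $z_2-z'_2$ has cokernel $q^{-1}R[z_2]$, and its kernel is the image of $\Delta$. Both are sums of copies of $R$, which has projective dimension one as a bimodule. Hence the complex splits:
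$$\Pi B_1\cong(q^{-1}+aq^3)R[z_2].$$
The map $\mathsf m$ induces an isomorphism in $a$-degree $0$, and multiplication by $z_1-z_2$ in $a$-degree $1$. For $\Delta$ the two degrees are interchanged. In each case the minimal complex is a single copy of $R$, with the stated shift.\done\\

The morphisms of $\cD_n$ include extension classes, so we must check that these too pass through crossings.

\begin{lemma}\label{slide}
Let $T$ be the Rouquier complex of the positive crossing of $k$ parallel strands with $l$ parallel strands. Then $T(X\boxtimes Y)T^{-1}\simeq Y\boxtimes X$ for all $X\in K^b(\cD_k)$ and $Y\in K^b(\cD_l)$. If $T$ is the complex of the full twist, then $TXT^{-1}\simeq X$ for all $X\in K^b(\cD_n)$.
\end{lemma}

\textbf{Proof:}

Let $u$ be the permutation of the braid, and let ${}^uM$ denote $M$ with both actions twisted by $u$. In the derived category, the total complex of $TMT^{-1}$ is naturally isomorphic to ${}^uM$.

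The bimodule $B_i$ is the cone of a nonzero map $tq^{-1}R\to T_i$, which is unique up to a scalar. So $TT_iT^{-1}\simeq T_j$ implies $TB_iT^{-1}\simeq B_j$. Passing to products and summands, we see that $TMT^{-1}$ is homotopy equivalent to a bimodule in $t$-degree $0$, for each Soergel bimodule $M$ that can occur in the statement. We can therefore choose mutually inverse homotopy equivalences of complexes of bimodules
$$i_M:{}^uM\to TMT^{-1},\qquad p_M:TMT^{-1}\to{}^uM$$
that induce the natural isomorphism above. Extend them to sums and shifts.

Let $f:M\to M'$ be a morphism in $\cD_n$ between such objects. By naturality, ${}^uf$ is the composite of $i_M$, of the map induced by $f$ on total complexes, and of $p_{M'}$. The middle map respects the filtration by $t$-degree, as one sees by representing $f$ on a free resolution of $M$. Since $i_M$ lands in $t$-degree $0$ and $p_{M'}$ vanishes in positive $t$-degrees, the composite can be computed on the graded piece of degree $0$. In other words, $p_{M'}\circ(TfT^{-1})\circ i_M={}^uf$ holds for chain maps over $\cD_n$.

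Now let $(M^\bullet,e)$ be a complex of such objects. Retract each $TM^jT^{-1}$ onto ${}^uM^j$ and apply (\ref{hpl}). The homotopy lowers the $t$-degree that comes from $T$ and $T^{-1}$, so only the first term of (\ref{hpl}) survives. This term is ${}^ue$.\done\\

Adjoin a formal square root of the shift $at$, and put
$$\Tr^k=(at)^{-k/2}\,\Pi^k,\qquad\theta=q(at)^{1/2}.$$
By a \emph{diagram} we mean a braid word which may also contain coupons labeled by Soergel bimodules, with the last $k$ strands closed on the right. Its \emph{value} is $\Tr^k$ of the corresponding tensor product.

\begin{proposition}\label{ribbon}
The value of a diagram depends only on the isotopy class of the ribbon graph that it represents with the blackboard framing. Stacking of ribbon graphs corresponds to the tensor product, and placing them side by side corresponds to $\boxtimes$.
\end{proposition}

\textbf{Proof:}

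Let $\mathbf V$ be the category with objects $n\ge0$, whose endomorphisms of $n$ are the isomorphism classes in $K^b(\cD_n)$, with the formal shifts adjoined. There are no other morphisms. Composition is the tensor product, and $\boxtimes$ makes $\mathbf V$ strict monoidal. By Lemma \ref{slide}, the crossings $c_{k,l}$ define a braiding on $\mathbf V$, and the full twists multiplied by $\theta^n$ define a natural twist $\theta_n$.

Joyal, Street and Verity \cite{JSV} proved the following. A braided category with a twist, and with partial trace operations satisfying their five axioms, is a full subcategory of a ribbon category, in which these operations are given by closing strands on the right. We check the axioms for $\Tr^k$.

Naturality and dinaturality are the first and third isomorphisms in (\ref{trace}). The vanishing axiom is $\Tr^0=\mathrm{id}$, $\Tr^k\Tr^l=\Tr^{k+l}$. By naturality of the braiding, the superposing axiom reduces to the second isomorphism in (\ref{trace}). The yanking axiom states that $\Tr^k(c_{k,k}^{\pm1})=\theta_k^{\pm1}$, and for $k=1$ it is Lemma \ref{markov}. Suppose that it holds for $k$ and $l$, and write
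$$c_{k+l,k+l}=(1\boxtimes c_{k,l}\boxtimes1)(c_{k,k}\boxtimes c_{l,l})(1\boxtimes c_{l,k}\boxtimes1).$$
Closing the last $l$ strands and applying the braid relation, we get
$$(c_{l,k}\boxtimes1)(\theta_l\boxtimes c_{k,k})(c_{k,l}\boxtimes1).$$
Closing $k$ more strands gives $c_{l,k}(\theta_l\boxtimes\theta_k)c_{k,l}=\theta_{k+l}$. The inverse crossing is treated in the same way.

Finally, a ribbon category defines a monoidal functor on isotopy classes of ribbon graphs \cite[Theorem I.2.5]{Tu}. On a diagram, this functor gives its value.\done

\section{The colored homology}\label{s4}

Present the knot $K$ as the closure of a braid $\beta$ with $m$ strands and writhe $0$. Then $m$ is odd. Let $\beta^{(n)}$ be obtained by replacing each strand with $n$ parallel strands, and put
$$\cK_n=\Tr^{n(m-1)}T(\beta^{(n)})\in K^b(\cD_n).$$
This is the value of the $0$-framed $n$-cable of the long knot $K$, so by Proposition \ref{ribbon} it is an invariant of $K$. A coupon can be slid along the cable from one end to the other, and hence
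\begin{equation}\label{central}
Y\cK_n\simeq\cK_nY\qquad\mbox{for every Soergel bimodule }Y.
\end{equation}

\begin{theorem}\label{main}
Let $K$ be a knot and let $\lambda$ be a partition of $n$. There is a finite-dimensional $(a,q,t)$-graded vector space $\cH_\lambda(K)$, an invariant of $K$, with the following properties.
\begin{itemize}
\item[(a)] For every $w$ of shape $\lambda$, the minimal complex of $\cK_nB_w$ consists of $\cH_\lambda(K)\otimes B_w$ and of finitely many bimodules $B_v$ with $\sh(v)<\lambda$.
\item[(b)] The Euler characteristic of $\cH_\lambda(K)$ is the reduced $\lambda$-colored HOMFLY-PT polynomial of $K$.
\item[(c)] $\cH_\lambda(\mathrm{unknot})=\C$, and $\cH_\lambda(K\#K')\cong\cH_\lambda(K)\otimes\cH_\lambda(K')$.
\end{itemize}
\end{theorem}

\textbf{Proof:}

\textit{Finiteness:}\quad Let $S$ be the polynomial ring in all $2mn$ variables at the ends of $\beta^{(n)}$. The terms of $h\cK_n$ are finitely generated $S$-modules, and so $H(\tau_v\cK_n)$ is finitely generated for each $v$. On this module the variables of the open strands act by zero, $z_j$ and $z'_j$ agree for $j>n$, and the variables at the two ends of any strand agree. Since $K$ is a knot, every component of the cable contains an open strand. Thus all variables act by zero, and $H(\tau_v\cK_n)$ is finite-dimensional. So the minimal complex of $\cK_n$ is finite.\\

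\textit{Part (a):}\quad Let $M_w$ be the minimal complex of $\cK_nB_w\simeq B_w\cK_n$. By (C1) and (C2), each $B_v$ that occurs in $M_w$ has $v=w$ or $\sh(v)<\sh(w)$. Let $V_w$ be the multiplicity space of $B_w$ in $M_w$. We must show that $V_v\cong V_w$ when $v$ and $w$ have the same shape.

Choose $X=YB_wY'$ with $U=\tau_v(X)\ne0$. No summand of $X$ has shape greater than $\sh(v)$. Decomposing $X$, we obtain
$$H(\tau_v(\cK_nX))\cong U\otimes V_v.$$
On the other hand, $\cK_nX\simeq YM_wY'$ by (\ref{central}), and by (C1) the underlying space of the complex $\tau_v(YM_wY')$ is $U\otimes V_w$. Hence $\dim V_v\le\dim V_w$. By symmetry the dimensions are equal, so this complex has zero differential. Then $U\otimes V_v\cong U\otimes V_w$ as graded spaces, and we can cancel $U$. We define $\cH_\lambda(K)=V_w$.\\

\textit{Part (b):}\quad Take classes in the Hecke algebra, with $t=-1$. We have $T_i-T_i^{-1}=q-q^{-1}$. By the proof of Lemma \ref{markov}, $\Tr^1$ induces the bimodule map with
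$$T_n^{\pm1}\mapsto\theta^{\pm1},\qquad 1\mapsto\frac{\theta-\theta^{-1}}{q-q^{-1}},\qquad\mbox{where }\theta^2=-aq^2.$$
This is the closure of the last strand in the HOMFLY-PT skein theory. So the class of $\cK_n$ is the central element represented by the cable. Its eigenvalue on the irreducible representation $\lambda$ is the reduced $\lambda$-colored polynomial, in the variables $\theta$ and $q$ (see \cite{Mo}). By (C3) and (a), this eigenvalue is the Euler characteristic of $\cH_\lambda(K)$.\\

\textit{Part (c):}\quad For the unknot, $\cK_n=R$. The complex of $K\#K'$ is $\cK_n\cK'_n$. By (\ref{central}), we need the multiplicity of $B_{\lambda'}$ in the minimal complex of $h(\cK_nB_{\lambda'}\cK'_n)$. Up to the shift in the definition of $B_{\lambda'}$, the latter is
$$h\cK_n\otimes_{R_{\lambda'}}h\cK'_n.$$
Replace the first factor by its minimal complex $L$ of $(R,R_{\lambda'})$-bimodules, and the second by its minimal complex $L'$ of $(R_{\lambda'},R)$-bimodules.

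The functor $-\otimes_{R_{\lambda'}}R$ takes indecomposable singular Soergel bimodules to indecomposable ones \cite{Wi}. It also reflects isomorphisms, so it preserves minimality. By (a), $L$ consists of $\cH_\lambda(K)\otimes R$ and of bimodules which induce to shapes smaller than $\lambda$. The same holds for $L'$. By (C1), the copies of $B_{\lambda'}$ in $L\otimes_{R_{\lambda'}}L'$ form $\cH_\lambda(K)\otimes\cH_\lambda(K')\otimes B_{\lambda'}$. The differentials between them are multiplications by polynomials of positive degree in $z$ or in $z'$, so none of these copies cancel.\done

\begin{remark}
For $n=1$, the functor $\tau_1$ just sets $z_1=0$. Thus $\cH_{(1)}(K)$ is the reduced triply graded homology of \cite{KR2,Ra}.
\end{remark}

\begin{remark}
Let $P$ be a bounded above complex of Soergel bimodules with $B_vP\simeq0$ whenever $\sh(v)<\lambda$, such as a categorified projector. For a complex $Q$, let $H(K;Q)$ be the homology of $h\Tr^n(\cK_nQ)$, that is, the triply graded homology of the closed cable with $Q$ inserted. Filtering $M_wP$ by the $t$-degree in $M_w$ gives a spectral sequence
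$$\cH_\lambda(K)\otimes H(\mathrm{unknot};B_wP)\ \Longrightarrow\ H(K;B_wP),\qquad\sh(w)=\lambda.$$
This relates our invariant to the unreduced theories.
\end{remark}

\section{Splitting of rows and columns}\label{s5}

Let $\lambda$ and $\mu$ be partitions of $k$ and $l$, and put $n=k+l$. We denote by $\lambda\cup\mu$ the diagram whose rows are those of $\lambda$ together with those of $\mu$, and by $\lambda+\mu$ the diagram whose columns are those of $\lambda$ together with those of $\mu$. The knot is omitted from the notation.

\begin{theorem}\label{split}
\begin{itemize}
\item[(a)] There is a differential on $\cH_{\lambda\cup\mu}$, with components of $(a,q,t)$-degrees $(0,-2j,1)$, $j\ge1$, whose homology is isomorphic to $\cH_\lambda\otimes\cH_\mu$. The isomorphism preserves the gradings $a$ and $t$.
\item[(b)] There is a differential on $\cH_{\lambda+\mu}$, with components of $(a,q,t)$-degrees $(0,2j,1-2j)$, $j\ge1$, whose homology is isomorphic to $\cH_\lambda\otimes\cH_\mu$. The isomorphism preserves the gradings $a$ and $q+t$.
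\end{itemize}
\end{theorem}

\textbf{Proof:}

Define $u\in S_n$ by $B_u=B_{\lambda'}\boxtimes B_{\mu'}$. An external product of minimal complexes is minimal, so
\begin{equation}\label{product}
H\big(\tau_u((\cK_k\boxtimes\cK_l)B_u)\big)\cong\cH_\lambda\otimes\cH_\mu.
\end{equation}
By a \emph{coloring} of the strands we mean a sequence $c$ of zeros and ones.\\

\textit{Rows:}\quad A coloring defines new coordinates: first the $z_i$ with $c_i=0$, in their order, and then the $z_i-1$ with $c_i=1$, in their order. For a bimodule $M$, let $M_{c,c'}$ be $M$ written in the coordinates of $c$ on the left and of $c'$ on the right. Let $\widehat M_{c,c'}$ be its completion at the new origin. We forget the $q$-grading. For Soergel bimodules the following rules hold.
\begin{itemize}
\item[(i)] The completion of $MM'$ at $(c,c'')$ is $\bigoplus_{c'}\widehat M_{c,c'}\widehat M'_{c',c''}$, the sum over the permutations $c'$ of $c$. This is the decomposition by the support of the middle copy of $R$.
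\item[(ii)] The completion of $B_{\mathbf k}$ at $(c,c')$ vanishes unless $c'\in S_{\mathbf k}c$. In that case it is the completion of $B_{\mathbf k^0}\boxtimes B_{\mathbf k^1}$, where $\mathbf k^0$ and $\mathbf k^1$ count the zeros and the ones in each block. Indeed, $B_{\mathbf k}$ is defined by one equation $\prod(x-z_i)=\prod(x-z'_i)$ for each block, and by Hensel's lemma each equation splits into two.
\item[(iii)] If $c_i=c_{i+1}$, the only nonzero completion of $T_i^{\pm1}$ is at $(c,c)$, and it is the completed Rouquier complex of a crossing of the same sign. If $c_i\ne c_{i+1}$, the completion at $(c,s_ic)$ is the identity bimodule in $t$-degree $0$. The completion at $(c,c)$ is contractible, because $z_i-z'_{i+1}$ is invertible in (\ref{dots}).
\end{itemize}

Put $\nu=\lambda\cup\mu$, so that $\nu'_i=\lambda'_i+\mu'_i$. Choose $c$ with $\lambda'_i$ zeros and $\mu'_i$ ones in the $i$-th block of $\nu'$. Define an additive functor on all bimodules by
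$$\tau^c(M)=\tau_u(M_{c,c}).$$
If $M$ is finitely generated, $\tau^c(M)$ can be computed from the completion. By (ii), $\tau^c(B_{\nu'})=\C$.

We claim that $\tau^c(B_v)=0$ if $\rho=\sh(v)<\nu$. By (C1), $B_v$ is a summand of $YB_{\rho'}Y'$, where $Y$ and $Y'$ are products of the $B_i$. By (i) and (ii), the completion of this bimodule is a sum of completions of bimodules
$$(Y_0B_{\mathbf k^0}Y'_0)\boxtimes(Y_1B_{\mathbf k^1}Y'_1),\qquad\mathbf k^0+\mathbf k^1=\rho'.$$
Suppose that one of them contains $B_{\lambda'}\boxtimes B_{\mu'}$. By (C1), the partial sums of $\mathbf k^0$ and $\mathbf k^1$ are at most those of $\lambda'$ and $\mu'$, respectively. Adding them gives $\rho'\le\nu'$, that is, $\rho\ge\nu$. This contradiction proves the claim.

Now apply $\tau^c$ to the minimal complex of $h(\cK_nB_{\nu'})$. By Theorem \ref{main}(a), the result is the space $\cH_\nu$ with some differential. Its components come from endomorphisms of $B_{\nu'}$ of positive even degree, so they have the degrees stated.

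To compute the homology, we use instead the original complex of finitely generated $S$-modules $h\Tr^{n(m-1)}(T(\beta^{(n)})B_{\nu'})$. Color each of the $m$ groups of parallel strands by $c$. As in the proof of finiteness, every variable of $S$ acts on $H(\tau^ch(\cK_nB_{\nu'}))$ by the color of its strand. So this homology does not change if we complete $S$ at the corresponding point. Completion commutes with $\tau^c$ and with Koszul homology. By (i)--(iii), the completion of $T(\beta^{(n)})B_{\nu'}$ is homotopy equivalent to the completion of
$$T(\beta^{(k)})B_{\lambda'}\boxtimes T(\beta^{(l)})B_{\mu'}.$$
For this complex the completion can be removed by the same argument. By (\ref{product}), the homology is $\cH_\lambda\otimes\cH_\mu$.\\

\textit{Columns:}\quad The shape of $u$ is $\lambda+\mu$. So $\cH_{\lambda+\mu}$ is the homology of
$$C(\gamma)=\tau_u\Tr^{n(m-1)}\big(T(\gamma)B_u\big)$$
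for $\gamma=\beta^{(n)}$. Denote the differential of this complex by $d$. Color the first $k$ components of the cable by $0$, and the others by $1$.

Consider a crossing $T_i^{\pm1}$ with coloring $c$ on the left, and put $\varepsilon=c_i-c_{i+1}$. Add to its differential the backward map $\varepsilon\Delta$ for $T_i$, and $\varepsilon\mathsf m$ for $T_i^{-1}$. Put $f_c=\sum c_jz_j$. By (\ref{dots}), the square of the new differential is
$$\varepsilon(z_i-z'_{i+1})=f_c(z)-f_{s_ic}(z').$$
On the tensor product of all crossings we get an operator $d+\xi$, where $\xi$ has degree $(0,2,-1)$. The squares telescope, and $f_c$ commutes with $B_u$ for the coloring $c$ at the ends of the braid. Hence $(d+\xi)^2=f_c(z)-f_c(z')$ on $T(\gamma)B_u$. This polynomial acts by zero on $C(\gamma)$, because $z_j=z'_j$ for the closed strands, and the other variables act by zero. So $d+\xi$ is a differential on $C(\gamma)$. By (\ref{hpl}), it induces a differential on $\cH_{\lambda+\mu}$, of the stated form, with homology $H(C(\gamma),d+\xi)$.

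If $\varepsilon=\pm1$, the deformed $T_i$ and $T_i^{-1}$ are isomorphic, by the identity on $B_i$ and by $\varepsilon$ on $R$. This isomorphism preserves $q+t$ and the parity of $t$. We may therefore replace $\gamma$ by the braid $\gamma'$ in which the strands of color $0$ always pass over those of color $1$. Its partial closure is isotopic to the $k$-cable and the $l$-cable placed side by side. By Proposition \ref{ribbon} and (\ref{product}),
$$H(C(\gamma'),d)\cong\cH_\lambda\otimes\cH_\mu.$$

It remains to see that adding $\xi$ does not change this homology. Write $d=d_1+d_2$ and $t=t_1+t_2$, where the index $1$ refers to crossings of equal colors, and the index $2$ to crossings of different colors. The operator $\xi$ preserves $t_1$ and lowers $t_2$. The complex $(C(\gamma'),d_2)$ is a direct sum over the ways of replacing each crossing of equal colors by $R$ or by $B_i$. Each resulting ribbon graph has its $0$-colored part above its $1$-colored part, and neither part has crossings. By Proposition \ref{ribbon}, its value is the external product of the values of the two parts. So $H(C(\gamma'),d_2)$ is concentrated in the degree $t_2=0$.

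Retract onto this homology, and apply (\ref{hpl}) once with $e=d_1$ and once with $e=d_1+\xi$. Both $\xi$ and the homotopy lower $t_2$, so in both cases the only nonzero term is $p\,d_1i$. Hence $H(C(\gamma'),d+\xi)\cong H(C(\gamma'),d)$.\done

\begin{remark}
In the conjectural picture of \cite{GNR}, the complex $\cK_n$ should define a complex of sheaves on the Hilbert scheme of $n$ points in the plane. Then $\cH_\lambda$ would be its fiber at a monomial ideal, and the two differentials would come from pulling the subscheme apart along the two axes. This is only a motivation, and it is not used in the proofs.
\end{remark}

We can now deduce the exponential growth. Let $P_\lambda(a,q,t)$ be the Poincar\'e polynomial of $\cH_\lambda(K)$. Inequalities between polynomials are meant coefficientwise.

\begin{corollary}
For every knot and every Young diagram $\nu$,
\begin{eqnarray}
P_\nu(a,1,t)&\ge&\prod_i P_{(\nu_i)}(a,1,t),\label{g1}\\
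P_\nu(a,t,t)&\ge&\prod_j P_{(1^{\nu'_j})}(a,t,t),\label{g2}\\
P_\nu(a,1,1)&\ge&P_{(1)}(a,1,1)^{|\nu|}.\label{g3}
\end{eqnarray}
If $\dim\cH_\nu=(\dim\cH_{(1)})^{|\nu|}$, then all three are equalities, both for $\nu$ and for every diagram obtained from $\nu$ by deleting rows and columns.
\end{corollary}

\textbf{Proof:}

The inequalities (\ref{g1}) and (\ref{g2}) follow by iterating the two parts of Theorem \ref{split}. For (\ref{g3}), apply (\ref{g1}) to $\nu$ and (\ref{g2}) to each of its rows. Now put $D=\dim\cH_{(1)}$, which is positive because the HOMFLY-PT polynomial is nonzero. If $\nu$ equals $\lambda\cup\mu$ or $\lambda+\mu$, then
$$\dim\cH_\nu\ge\dim\cH_\lambda\cdot\dim\cH_\mu\ge D^{|\lambda|}D^{|\mu|}.$$
So the equality $\dim\cH_\nu=D^{|\nu|}$ passes to $\lambda$ and $\mu$. For such diagrams, the two sides of each of (\ref{g1})--(\ref{g3}) have the same sum of coefficients.\done

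\section{Specialization to $sl(N)$}\label{s6}

Let $\lambda$ be a partition of $n$ with at most $N$ rows, and put $B=B_{\lambda'}=B_w$. The polynomial
$$W=\sum_{i=1}^n\big(z_i^{N+1}-z_i'^{\,N+1}\big)$$
acts by zero on each Soergel bimodule $Y$, so $Y$ defines a matrix factorization $\MF(Y)$ of $W$. Apply $\MF$ to the Rouquier complex of a braid, and identify the variables on the closed strands. The result is the $sl(N)$ complex of Khovanov and Rozansky, which is a tangle invariant \cite{KR1,Ra}.

We shall see below that $\MF(B)$ is indecomposable. Let $\tau^N$ be the functor of its multiplicity. Tensor the $sl(N)$ complex of the $0$-framed $n$-cable of the long knot $K$ with $\MF(B)$, apply $\tau^N$, and take homology. This gives a bigraded knot invariant $\cH^N_\lambda(K)$, the reduced $\lambda$-colored $sl(N)$ homology.

\begin{theorem}\label{slN}
There is a differential $d_N$ on $\cH_\lambda(K)$, with components of $(a,q,t)$-degrees $(j,2(N+1)j,1-j)$, $j\ge1$, whose homology is isomorphic to $\cH^N_\lambda(K)$. The two gradings of the latter correspond to $q-2(N+1)a$ and $t+a$. For large $N$ we have $d_N=0$, and so $\cH^N_\lambda(K)\cong\cH_\lambda(K)$.
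\end{theorem}

\textbf{Proof:}

We follow the strategy of Rasmussen \cite{Ra}. Consider bounded complexes of bimodules with an operator $\eta$ of $(a,q)$-degree $(1,2N+2)$, such that $\eta^2=0$ and $\eta$ is a null-homotopy of $W$. We work in their derived category. A Soergel bimodule is such an object, with $\eta=0$. On a tensor product, the operators $\eta$ are added. On $\Pi X$, with Koszul generator $\kappa$, we use
$$\eta-\frac{z_{n+1}^{N+1}-z_{n+1}'^{\,N+1}}{z_{n+1}-z'_{n+1}}\,\kappa.$$
The functor $\MF$ replaces an object by a bounded model that is free over $\C[z,z']$, and adds $\eta$ to the differential. It turns $\Pi$ into the closure of a strand.

The commutator with $\eta$ is a square-zero derivation $\delta$ on the groups $\Ext(X,Y)$ over $\C[z,z']$. Call $X$ \emph{negligible} if its identity map is $\delta$-exact. In that case $\MF(X)$ is contractible, since its identity is homotopic to a nilpotent map. Tensor products and $\Pi$ preserve negligible objects.

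\textit{Claim:}\quad For a Soergel bimodule $X$, the object $\Pi^kX$ is a direct summand of $a^kY\oplus Z$, where $Y$ is a Soergel bimodule and $Z$ is negligible.

By induction on $k$, and as in Lemma \ref{markov}, it suffices to close one strand of the identity bimodule or of $B_1$. The identity gives $R[z_2]\oplus R[z_2]\kappa$, with $\eta=-(N+1)z_2^N\kappa$. Resolve $B_1$ by the Koszul complex on the differences of the two elementary symmetric polynomials. After setting $z_2=z'_2$, these differences become $z_1-z'_1$ and $z_2(z_1-z'_1)$. A row operation replaces the second by $0$, and the first can then be eliminated. We again get $R[z_2]\oplus R[z_2]\kappa$, now with $\eta$ a nonzero multiple of $\sum_{i+j=N-1}z_1^iz_2^j\,\kappa$. In both cases $\eta$ is, up to a scalar, monic in $z_2$. So the object is the sum of a negligible one and of finitely many copies of $R\kappa$. This proves the claim.

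For Soergel bimodules $Y$ and $Y'$, adjunction identifies $\Ext(Y,Y')$ with the homology of $\Pi^n(Y^\vee Y')$, where $Y^\vee$ is the dual bimodule. Under this identification $\delta$ corresponds to $\eta$, and $\Ext^0$ to $a$-degree $n$. By the claim, the $\delta$-homology is concentrated in $\Ext^0$. Hence the space of morphisms $\MF(Y)\to\MF(Y')$ is
\begin{equation}\label{full}
\Hom(Y,Y')\,/\,\delta\Ext^1(Y,Y').
\end{equation}

Let $\epsilon:\Ext(B,B)\to\C$ be the projection onto the scalar endomorphisms. The bimodule $B$ is a complete intersection, with equations of degree at most $2\lambda'_1\le2N$. So $\Ext^1(B,B)$ lies in $q$-degrees at least $-2N$, and therefore $\epsilon\delta=0$. By (\ref{full}), $\MF(B)$ is indecomposable, and $\tau^N\MF(Y)\cong\tau_w(Y)$ naturally in the Soergel bimodule $Y$.

For $X\in\cD_n$ we have
$$\tau_w(X)=\Ext(B,X)\,/\,\{f:\ \epsilon(gf)=0\mbox{ for all }g\in\Ext(X,B)\},$$
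and we use this formula for all $X$. Since $\epsilon\delta=0$, the derivation $\delta$ descends to a natural differential on $\tau_w(X)$ whenever $X$ carries an operator $\eta$.

The two additive functors $H(\tau_w(-),\delta)$ and $\tau^N\MF$ vanish on negligible objects, and they agree on Soergel bimodules. Morphisms between objects $a^kY$, for a fixed $k$, are ordinary bimodule maps. By the claim, the two functors are therefore naturally isomorphic on the objects $\Pi^kX$, and the first is concentrated there in $a$-degree $k$.

Apply this to the double complex $\big(\tau_w\Tr^{n(m-1)}(T(\beta^{(n)})B),\,d,\,\delta\big)$. Its $\delta$-homology lies in a single $a$-degree, and it is the complex that defines $\cH^N_\lambda(K)$. So the total homology is $\cH^N_\lambda(K)$. Its $d$-homology is $\cH_\lambda(K)$, and (\ref{hpl}) gives the differential $d_N$, with the stated degrees. Finally, $\cH_\lambda(K)$ is finite-dimensional, so $d_N=0$ as soon as $2(N+1)$ exceeds the span of its $q$-degrees.\done

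\begin{remark}
The homology $\cH^1_{(1)}(K)$ is one-dimensional \cite{Ra}. Let $\lambda$ be obtained from $\nu$ by deleting rows and columns. By Theorem \ref{split}, a sequence of differentials leads from $\cH_\nu$ to $\cH_\lambda\otimes\cH_{(1)}^{\otimes(|\nu|-|\lambda|)}$. Applying $d_1$ to the last factors leads further to $\cH_\lambda$. This is the color reduction for arbitrary diagrams.
\end{remark}

\end{document}
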